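# The tangent flow of a finite-time Kähler–Ricci singularity is unique and algebraically determined

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that at every finite-time singularity of the Kähler–Ricci flow on a compact Kähler manifold, the tangent flow is unique and depends only on the analytic germ of the limiting contraction. It is the two-step degeneration of that germ predicted by Sun and Zhang. Consequences include the Jian–Song conjecture on smooth Fano fibrations, the Feldman–Ilmanen–Knopf conjecture in all dimensions, and Type II singularities on general cubic surface fibrations.

## 1. Introduction

Let $X$ be a compact Kähler manifold of dimension $n\ge2$, and let $\partial_t\omega=-\operatorname{Ric}(\omega)$ be a Kähler–Ricci flow with maximal time $T<\infty$. By a theorem of Hacon and Xie (see [JS3, Theorem 2.1]), the limiting class is $\pi^*[\omega_Y]$ for a map $\pi:X\to Y$ with connected fibres onto a normal Kähler space. The bundle $-K_X$ is $\pi$-ample.

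### Previous results

Jian and Song [JS3, JS4] proved Type I bounds for the scalar curvature and the fibre diameters. By their work and that of Bamler [Ba] and Hallgren–Zhang [HZ], rescalings at a point *subconverge* to possibly singular shrinkers, and these are polarized Fano fibrations.

Sun and Zhang [SZ, §6] conjectured that the limit is unique and is obtained from $\pi$ by minimizing a weighted volume. The problem is restated as open in [JS4, Conjecture 1.3]. The main known cases and related results are these.

* When $Y$ is a point, the conjecture is due to Chen–Sun–Wang [CSW], Dervan–Székelyhidi [DSz] and Han–Li [HL].
* On surfaces, all singularities are Type I [CHM, CCHZ, XZ2].
* Locally trivial Fano bundles are treated in [JS1, JS2], with a Type I bound when the fibre is Kähler–Einstein.
* For the blow-down of a divisor to a smooth point, Xu–Zhang [XZ1] identified the limit *assuming* a Type I curvature bound.
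* The purely algebraic two-step degeneration was constructed in [HMQWZ]. Uniqueness and K-polystability of *smooth* shrinkers are proved in [EZ].

### New results

For $q\in Y$, let
$$\mathcal R_q=\bigoplus_{m\ge0}\mathcal R_m,\qquad \mathcal R_m=\pi_*\mathcal O(-mK_X)_q .$$
Its elements are functions on a normal germ $(\mathsf C_q,o)$ of dimension $n+1$, obtained from the total space of $K_X$ by contracting the zero section via $\pi$. Let $\mathfrak n$ be the ideal of $o$.

An *order function* assigns to each homogeneous element a value $\lambda\in\mathbb R\cup\{\infty\}$, with
$$\lambda|_{\mathbb C^*}=0,\qquad \lambda(0)=\infty,\qquad \lambda(\sigma+\sigma')\ge\min(\lambda(\sigma),\lambda(\sigma')),\qquad \lambda(\sigma\sigma')\ge\lambda(\sigma)+\lambda(\sigma').$$
We require that on each $\mathcal R_m$ it takes finitely many values below any given bound. The algebra $\operatorname{gr}_\lambda\mathcal R_q$ is graded by the pairs $(m,\lambda)$. The *weighted volume* is
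$$\mathbb W(\lambda)=\limsup_{m\to\infty}m^{-n}\sum_c e^{-c/m}\dim\operatorname{gr}^c_\lambda\mathcal R_m .$$

A multiplicative order function is a *normalized valuation* if, for some $b>0$, the function $\lambda+bm$ lies between two positive multiples of $\operatorname{ord}_{\mathfrak n}$, and the ideals $\mathfrak a_p=\{\lambda+bm\ge p\}$ satisfy $\operatorname{lct}_o(\mathfrak a_p)\le b/p$ for all $p>0$.

The basic example is $\lambda=v-m\operatorname{ld}(v)$, where $v$ is a valuation centred in $\pi^{-1}(q)$ with finite log discrepancy $\operatorname{ld}(v)$. Indeed, for $b>\operatorname{ld}(v)$ the valuation $\lambda+bm$ is centred at $o$ and has log discrepancy $b$, so Izumi's inequality applies. Here $\mathbb W(\lambda)$ is the weighted volume of $v$ in [SZ], up to a dimensional constant.

*Tame shrinkers* $Z$ and their anticanonical rings $B(Z)$ are defined in §2. Degeneration of graded algebras is defined in §3.

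**Theorem A.** *For each $q\in Y$, all tangent flows at points of $\pi^{-1}(q)$ are generated by a single tame shrinker $Z_q$. Up to biholomorphic isometry preserving the potential, $Z_q$ depends only on the germ of the complex manifold $X$ along $\pi^{-1}(q)$. More precisely:*

1. *$\mathbb W$ has a unique minimizer $\lambda_q$ among normalized valuations. The Gaussian density at $q$ is $e^{-n}\mathbb W(\lambda_q)$.*
2. *$\operatorname{gr}_{\lambda_q}\mathcal R_q$ is finitely generated, and it degenerates to $B(Z_q)$ by an equivariant special test configuration.*
3. *If $\lambda$ is an order function and $\operatorname{gr}_\lambda\mathcal R_q$ degenerates to $B(Z)$ for a tame shrinker $Z$, then $\lambda=\lambda_q$ and $Z\cong Z_q$.*

Part 3 lets one read off singularity models from the complex geometry. Below, *Type I* means $|\mathrm{Rm}|\le C/(T-t)$ on all of $X$.

**Corollary B.** *Suppose $\pi$ is a submersion onto a $k$-dimensional manifold and every fibre $F_q$ is Kähler–Einstein (equivalently, K-polystable). Then the flow is Type I and $Z_q=\mathbb C^k\times F_q$.*

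This is [JS1, Conjecture 1.1]. The complex structure of the fibres may vary.

For $1\le l\le e$, the total space $N$ of $\mathcal O(-1)^{\oplus l}\to\mathbb P^e$ carries an asymptotically conical shrinker, by [FIK] for $l=1$ and by [Li] in general.

**Corollary C.** *Suppose $\pi$ is an isomorphism away from a compact $k$-dimensional manifold $\Sigma\subset Y$, and near each fibre over $\Sigma$ it is isomorphic to $\mathbb C^k$ times the contraction of the zero section of $N$. Then the flow is Type I and $Z_q=\mathbb C^k\times N$ for $q\in\Sigma$.*

This covers the blow-up of any connected submanifold of a manifold, and standard flipping contractions. The case $k=0$, $l=1$ is the Feldman–Ilmanen–Knopf conjecture, with no symmetry or curvature assumption.

**Corollary D.** *Let $X\subset\mathbb P^1\times\mathbb P^3$ be a general hypersurface of bidegree $(e,3)$, $e\ge1$. No flow whose limiting contraction is $X\to\mathbb P^1$ is Type I. At a nodal fibre $F$, the tangent flow is $\mathbb C\times F$.*

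Theorem A identifies the limit space, metric and potential. It makes no claim about where a marked point of $X$ lands inside $Z_q$, which the formulation in [JS4] also asks about.

### Method

Section 2 proves stability and rigidity for singular noncompact shrinkers, applying Berndtsson's convexity [Be] to finite-dimensional Bergman paths. Section 3 deduces that a germ degenerates to at most one shrinker. It uses the two-lattice construction of Blum–Xu [BX] and a convexity argument in the spirit of [HL]. Sections 4 and 5 show that every tangent flow is such a degeneration, following the three-circles scheme of Donaldson–Sun [DS]. The results on the flow that we quote, several from recent preprints, are stated in §4.1.

**Conventions.** Put $\Delta=\operatorname{tr}_\omega i\partial\bar\partial$, $\Box=\partial_t-\Delta$, $R=\operatorname{tr}_\omega\operatorname{Ric}$ and $dV=(2\pi)^{-n}\omega^n/n!$. A metric on $-K$ is a volume form $e^{-\phi}$. For a section $s$ of $-mK$, put $\|s\|_\phi^2=\int|s|^2e^{-(m+1)\phi}$.

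If $\alpha=i\partial\bar\partial\phi>0$ on a manifold admitting a complete Kähler metric, Hörmander's estimate [De] says that for $m\geq 0$ and every $L^2$ section $u$,
$$\|u-\Pi u\|_\phi^2\le\frac1{m+1}\int|\bar\partial u|_\alpha^2\,e^{-(m+1)\phi},\tag{H}$$
where $\Pi$ is the projection onto holomorphic sections. This applies to weakly pseudoconvex Kähler manifolds and to quasi-projective manifolds.

## 2. Tame shrinkers

### 2.1 Definitions

A *polarized Fano fibration* $(Z,\xi)$ is a klt variety $Z$, projective over the affine variety $\operatorname{Spec}H^0(\mathcal O_Z)$, with $-K_Z$ relatively ample, together with a holomorphic vector field $\xi$. One requires that $\operatorname{Im}\xi$ generates a compact torus $\mathbb T$ of algebraic automorphisms, and that nonconstant homogeneous functions have positive $\xi$-weight. Set
$$B=B(Z)=\bigoplus B_{m,\lambda},\qquad B_{m,\lambda}=\{s\in H^0(Z_{\rm reg},-mK):\mathcal L_\xi s=\lambda s\},\qquad B_m=\bigoplus_\lambda B_{m,\lambda}.$$

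We use the following standard facts. Holomorphic weight vectors are algebraic, and each $B_{m,\lambda}$ is finite-dimensional. The ring $B$ is a finitely generated normal domain of dimension $n+1$, and $Z=\operatorname{Proj}B$. The cone $\operatorname{Spec}B$ is Gorenstein and klt. Its canonical module is generated by the canonical volume form $\Omega$ of the total space of $K_{Z_{\rm reg}}$, which has degree $(1,0)$. Let $\Gamma\subset\mathbb Z\times\mathbb R$ be the group generated by the degrees of $B$.

**Definition 2.1.** A *tame shrinker* is a polarized Fano fibration with a smooth $\mathbb T$-invariant probability measure $\mu=e^{-\phi}=e^{-f}dV$ on $Z_{\rm reg}$, such that $\omega=i\partial\bar\partial\phi$ is Kähler, $\xi=\nabla^{1,0}f$, and:

* **(T1)** $\phi$ is a locally bounded metric on $-K_Z$, and $f$ extends to a continuous exhaustion of $Z$.
* **(T2)** $0\le R\le C$.
* **(T3)** $|s|^2e^{-m\phi}\le Cm^ne^{Cf}\|s\|^2_\phi$ for all $m\ge1$ and $s\in B_m$.

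The first condition on $\omega$ is the soliton equation $\operatorname{Ric}+i\partial\bar\partial f=\omega$. On a smooth or orbifold shrinker with a uniform Sobolev inequality, (T3) follows by Moser iteration from $\Delta(|s|^2e^{-m\phi})\ge-mn|s|^2e^{-m\phi}$. So the models in Corollaries B–D are tame.

Let $\gamma_t$ be the flow of $\operatorname{Re}\xi$, so that $\gamma_t^*s=e^{t\lambda/2}s$ on $B_{m,\lambda}$. Put
$$\theta=|\xi|^2+R-n,\qquad a=n+1,\qquad r=\theta+a\ge1 .$$
The soliton identities say that $f-\theta$ is constant and
$$\partial_t\gamma_t^*\phi=\gamma_t^*\theta,\qquad \partial_t\gamma_t^*r=\gamma_t^*(r-1-R).\tag{2.1}$$

Fix a large $L$. By (T2), every backward orbit enters $\{r<L\}$ and stays there. Along forward orbits starting on $\{r=L\}$, we have $r\asymp e^t$ and $\gamma_t^*\phi-\phi\asymp e^t-1$. Hence each $s\in B_{m,\lambda}$ is $L^2$, even after multiplication by a power of $r$. Also $|s|^2e^{-m\phi}$ is bounded when $m\ge1$.

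Differentiating the constant function $t\mapsto\int\gamma_t^*(|s|^2e^{-(m+1)\phi})$ gives
$$\int\theta\,|s|^2e^{-(m+1)\phi}=\frac{\lambda}{m+1}\|s\|_\phi^2.\tag{2.2}$$
For $s=1$ this gives $\theta=f-\mathcal N-n$, where $\mathcal N=\int f\,d\mu-n$ is the entropy. Applied to the powers of $s$, it gives $\lambda\ge-nm$. So the degree
$$d=\lambda+am$$
is positive on all nonconstant homogeneous elements. None of this uses (T3).

### 2.2 Bergman paths

Let $(s_j)$ be an orthonormal basis of $\bigoplus_{\lambda\le m^2}B_{m,\lambda}$ consisting of vectors of weights $\lambda_j=mx_j$. Put
$$c_j=\frac{e^{-x_j}}{\sum_le^{-x_l}},\qquad \beta_m=\sum c_j|s_j|^2e^{-(m+1)\phi}.$$

Multiply by the first $m$ powers of a fixed section with $m$-degree at least one, and use $\dim B_{d\le D}\le CD^{n+1}$. This gives
$$\dim B_{m,\lambda\le Km}\le C(K+a)^{n+1}m^n.\tag{2.3}$$

**Lemma 2.2.** *We have $m^{-n}\sum e^{-x_j}\to e^{\mathcal N+n}$. Moreover $\beta_m\to\mu$ pointwise on $Z_{\rm reg}$, and $\int r\,|\beta_m-\mu|\to0$.*

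*Proof.* Let $s_j$ temporarily run over all weights. By Peter–Weyl, these form a basis of the $L^2$ holomorphic sections. The usual peak section argument needs only (H) and the submean inequality. It gives $m^{-n}\sum|s_j|^2e^{-(m+1)\phi}\to dV$ pointwise on $Z_{\rm reg}$.

Since $\sum e^{t\lambda_j}|s_j|^2=\gamma_t^*\sum|s_j|^2$, it follows that
$$\frac1m\log\frac{\sum e^{t\lambda_j}|s_j|^2}{\sum|s_j|^2}\longrightarrow\gamma_t^*\phi-\phi=t\theta+o(t).$$
By Chernoff's inequality, the masses $|s_j(z)|^2$ concentrate where $x_j$ is near $\theta(z)$. So for bounded continuous $h$ on $[-n,\infty)$,
$$m^{-n}\sum h(x_j)|s_j|^2e^{-(m+1)\phi}\to h(\theta)\,dV\quad\text{pointwise.}$$

Let $h$ have compact support. On $\{r\le D\}$ the convergence is dominated, by (T3). By (2.2), Markov's inequality and (2.3), the integral over $\{r>D\}$ is $O(1/D)$. Therefore $m^{-n}\sum h(x_j)\to\int h(\theta)\,dV$.

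By (2.3), this extends to $h=e^{-x}$ and $h=xe^{-x}$, and the truncation $x_j\le m$ has no effect. The first two claims follow. By (2.2) we also get $\int r\beta_m\to\int r\,d\mu$, and Scheffé's lemma gives the last claim. ∎

From now on, $m\to\infty$ through factorials. Suppose we are given numbers $p_j$ with $|p_j|\le C(\lambda_j+am)$, where $C$ is independent of $m$. Define
$$\phi^m_t=\frac1m\log\sum c_je^{tp_j}|s_j|^2,\qquad L_m(t)=-\log\int e^{-\phi^m_t},\qquad S_m=\sum c_j\frac{p_j}m .$$

**Lemma 2.3.** *There is a locally bounded invariant metric $\psi$ on $-K_Z$, smooth and strictly plurisubharmonic on $Z_{\rm reg}$, with $\int r^2e^{-\psi}<\infty$, such that for bounded $t$ and large $m$,*
$$\psi-C\le\phi_t^m\le\psi+Cr,\qquad|\dot\phi^m_t|\le Cr.\tag{2.4}$$
*We may arrange that any finitely many given elements of $B$ are $L^2$ for $\psi$. Moreover, $\phi_0^m\to\phi$, $L_m(0)\to0$ and $L_m'(0)-S_m\to0$.*

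*Proof.* Choose weight vectors $b_l\in B_{m_0}$ that embed $Z$ in a projective space. Add their products with high powers of the generators of $B_0$, and put $\psi=m_0^{-1}\log\sum|b_l|^2$. On $\{r=L\}$ we then have $\gamma_t^*\psi\ge\psi+Kt-C$ for $t\geq0$, with $K$ as large as we wish. This gives the integrability claims, and also $\phi\le\psi+Cr$.

Let $s\in B_{k,\lambda}$ with $k\ge1$. Then $s^{m/k}$ has norm at most $C_s^m$. It is a combination of $s_j$ with $x_j=\lambda/k$, and for these $c_j\ge m^{-n}/C_s$. By Cauchy–Schwarz,
$$|s|^2e^{-k\phi_t^m}\le C_s\max_je^{-tkp_j/m},\tag{2.5}$$
where the maximum is over those $s_j$ that occur in $s^{m/k}$. Taking $s=b_l$ gives the lower bound in (2.4).

By (T3), $\phi_0^m\le\phi+Cr$. Also $\phi_t^m\le\gamma_{C|t|}^*\phi_0^m+Ca|t|$. Together with (2.1), these give the upper bound. Convexity in $t$ then bounds $\dot\phi_t^m$.

Finally, $\phi_0^m=\phi+m^{-1}\log(\beta_m/\mu)\to\phi$, so $\int r\,|e^{-\phi_0^m}-\mu|\to0$ by dominated convergence. Since $S_m=\int\dot\phi_0^m\beta_m$, Lemma 2.2 finishes the proof. ∎

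Take $p_j=\eta(\deg s_j)$ for a homomorphism $\eta:\Gamma\to\mathbb R$. Then $\phi_t^m-t\eta(1,0)$ is a pullback of $\phi_0^m$ by an automorphism, so $L_m'=\eta(1,0)$. Hence
$$S_m(\eta)\to\eta(1,0).\tag{2.6}$$

**Proposition 2.4.**

*(a) For a nonzero functional $\ell$ on $B_{k,\lambda}$ and large $m$, the logarithm of the dual norm, $\log\|\ell\|^2_{\phi_t^m}$, is convex in $t$. In particular $L_m$ is convex.*

*(b) If $t_0>0$ and $L_m'(t_0)-L_m'(0)\to0$, then a subsequence of $\phi^m_{t_0}-L_m(t_0)$ converges almost everywhere to $g^*\phi$, for an automorphism $g$ of $(Z,\xi)$.*

*Proof.* Write $\varphi=\phi_t^m$ and $\alpha=i\partial\bar\partial\varphi>0$. For fixed $m$, both $\dot\varphi$ and $\ddot\varphi$ are bounded. Joint plurisubharmonicity gives $|\bar\partial\dot\varphi|_\alpha^2\le\ddot\varphi$.

(a) This is Berndtsson's computation. By $\mathbb T$-invariance, $\Pi(\dot\varphi s)\in B_{k,\lambda}$ for $s\in B_{k,\lambda}$. So the curvature of the family of norms on $B_{k,\lambda}$ is
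$$(k+1)\int\ddot\varphi\,|s|^2e^{-(k+1)\varphi}-(k+1)^2\|\dot\varphi s-\Pi(\dot\varphi s)\|_\varphi^2 .$$
This is nonnegative by (H), so dual norms are log-convex.

(b) Let $\mu_t^m=e^{L_m(t)-\varphi}$ and $u=\dot\varphi-L_m'(t)$. Integrals below are taken against $\mu_t^m$ on $Z_{\rm reg}$, and $0\le t\le t_0$. We have $\int u=0$, and $\int u^2\le C$ by (2.4).

*Step 1: an auxiliary metric.* Put $\varphi'=\log(e^\varphi+e^\psi)$ and $\alpha'=i\partial\bar\partial\varphi'$. Then $0\le\varphi'-\varphi\le C$ and
$$\alpha'\ge\frac{e^\varphi\alpha+e^\psi i\partial\bar\partial\psi}{e^\varphi+e^\psi}.$$
So $\alpha'\ge c\alpha$. On each compact $K\subset Z_{\rm reg}$ we also have $\alpha'\ge c_K\omega$, and $\int_K\operatorname{tr}_\omega\alpha'\le C_K$ because $\varphi'$ is locally bounded. All these constants are uniform in $m$ and $t$.

Invariant holomorphic functions are constant. So (H) for $\varphi'$ gives
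$$\int|h|^2\le C\int|\bar\partial h|^2_{\alpha'}\quad\text{for invariant }h\in L^2\text{ with }\int h=0.\tag{2.7}$$
Thus there is a unique invariant $h$ of mean zero with $\int\langle\bar\partial h,\bar\partial\chi\rangle_{\alpha'}=\int u\bar\chi$ for all $\chi\in L^2$ of finite energy. It is smooth and depends measurably on $t$. Its gradient $v=\nabla^{1,0}_{\alpha'}h$ satisfies
$$\operatorname{div}v=-u,\qquad\int|v|^2_{\alpha'}\le C,\tag{2.8}$$
where the divergence is taken with respect to $\mu_t^m$.

*Step 2: a Bochner inequality.* We claim that
$$\int\big(|v|_\alpha^2+|\bar\partial v|^2_{\alpha'}\big)\le\int u^2.\tag{2.9}$$
For a compactly supported $(1,0)$ field $V$, integration by parts gives
$$\int|\operatorname{div}V|^2=\int\big(|V|_\alpha^2+\partial_{\bar j}V^i\,\overline{\partial_{\bar i}V^j}\big).$$
If $V$ is a gradient for some Kähler metric, the last term equals $|\bar\partial V|^2$ in that metric.

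Let $\kappa$ be a complete invariant Kähler metric on $Z_{\rm reg}$. For the metric $\alpha'+\delta\kappa$, solve the resolvent equation $-\operatorname{div}\nabla^{1,0}h_{\delta,\epsilon}+\epsilon h_{\delta,\epsilon}=u$. Completeness lets us apply the identity to cutoffs of $\nabla^{1,0}h_{\delta,\epsilon}$. Since $\|u-\epsilon h_{\delta,\epsilon}\|\le\|u\|$, this gives the analogue of (2.9).

As $\delta\downarrow0$, the Dirichlet forms increase to that of $\alpha'$, so the resolvents converge. Then let $\epsilon\downarrow0$, using (2.7). Both limits are locally smooth by ellipticity, and Fatou's lemma gives (2.9).

Testing the equation for $h$ against $u$ gives $2\int u^2\le\int|v|_\alpha^2+\int|\bar\partial u|_\alpha^2$. With (2.9), this yields
$$\int|\bar\partial v|_{\alpha'}^2\le\int\ddot\varphi-\int u^2=L_m''(t).\tag{2.10}$$

*Step 3: the limit.* On $K$ we have $|\bar\partial v|_\omega\le C_K|\bar\partial v|_{\alpha'}(\operatorname{tr}_\omega\alpha')^{1/2}$. By (2.8) and (2.10), the fields $v$ are bounded in $L^2(K\times[0,t_0])$, and $\bar\partial v\to0$ in $L^1(K\times[0,t_0])$.

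By (2.4) and compactness of plurisubharmonic functions, a subsequence of $\mu_t^m$ converges in $L^2_{\rm loc}$ for every $t$. The limit is a continuous path $\mu_t$ with $\mu_0=\mu$. Equation (2.8) says $\partial_t\mu_t^m=\mathcal L_{\operatorname{Re}v}\mu_t^m$. Passing to a weak limit gives
$$\partial_t\mu_t=\mathcal L_{\operatorname{Re}v_t}\mu_t,$$
where $v_t$ is an invariant holomorphic field on $Z_{\rm reg}$ for almost every $t$.

Such fields act as graded derivations of $B$. So they lie in the finite-dimensional Lie algebra of $\operatorname{Aut}(Z,\xi)$, and $t\mapsto v_t$ is square integrable. Integrating it in that group gives $\mu_{t_0}=g^*\mu$. ∎

**Proposition 2.5.** *Two tame shrinkers $\phi,\phi'$ on the same $(Z,\xi)$ differ by an automorphism.*

*Proof.* Both $r$ and $r'$ grow like $e^t$ along orbits. So for some $C$ we have $\theta'\le\gamma_C^*\theta$ outside a compact set. By (2.1) and (T1), $\phi'\le\gamma_C^*\phi+C'$. The same holds with the roles reversed.

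Choose the $s_j$ to be orthogonal for $\phi'$ as well, and write $\|s_j\|_{\phi'}^2=e^{-p_j}$. The two inequalities give $|p_j|\le C(\lambda_j+am)$. Now $\phi_1^m$ is the Bergman metric of $\phi'$. Lemma 2.3 at both ends gives $L_m'(1)-L_m'(0)\to0$ and $\phi_1^m-L_m(1)\to\phi'$. Apply Proposition 2.4(b). ∎

### 2.3 Stability

A *filtration* of $B$ is a family of homogeneous ideals $\mathfrak a_p=\{\mathcal G\ge p\}$ with $\mathfrak a_p\mathfrak a_{p'}\subset\mathfrak a_{p+p'}$, such that $d/C\le\mathcal G\le Cd$ on nonzero homogeneous elements. Choose the basis $s_j$ adapted to the filtration, and put $p_j=\mathcal G(s_j)$. The resulting number $S_m(\mathcal G)$ depends only on the dimensions of the filtered pieces. We write $\mathcal J$ for multiplier ideals on $\operatorname{Spec}B$.

**Proposition 2.6.**

*(a) If $\operatorname{lct}(\mathfrak a_p)\le b/p$ for all $p>0$, then $\limsup S_m(\mathcal G)\le b$.*

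*(b) If $\mathcal J(\mathfrak a_p^{c/p})\subset\{\mathcal G>c-b\}$ for all $p,c>0$, and $S_m(\mathcal G)\to b$, then $\operatorname{gr}_{\mathcal G}B\cong B$ as $\Gamma$-graded algebras.*

The inclusion in (b), with $c=b$, implies the hypothesis of (a).

*Proof.* We first prove the following.

*Claim.* If a functional $\ell\neq0$ on $B_{k,\lambda}$ vanishes on $B_{k,\lambda}\cap\mathcal J(\mathfrak a_p^{c/p})$ for all $p$, then $\log\|\ell\|^2_{\phi_t^m}$ has slope at most $c$.

Integration along the fibres of $K_Z$ shows that $\|s\|^2_{\phi_t^m}$ is a fixed multiple of $\int_{D_t}|s|^2|\Omega|^2$, where
$$D_t=\Big\{\sum c_je^{tp_j}|s_j|^2<1\Big\}\subset\operatorname{Spec}B .$$
Fix $m$ and $\epsilon>0$, and take $p$ large. Let $|\mathfrak a_p|^2$ be the sum of squares of homogeneous generators. Since $s_j^{\lceil p/p_j\rceil}\in\mathfrak a_p$, for $t\geq0$ the set $D_t$ contains $\{|\mathfrak a_p|^2<e^{-(1+\epsilon)pt-C}\}$.

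On a log resolution of $\mathfrak a_p$, expand $s=\sum s_{E,l}z_1^l$ near a general point of each divisor $E=\{z_1=0\}$ over the vertex. Integration in $z_1$ gives
$$\int_{D_t}|s|^2|\Omega|^2\ge c'e^{-(1+\epsilon)ct}\sum_E\ \sum_{l+\operatorname{ld}(E)\le\frac cp\operatorname{ord}_E\mathfrak a_p}\|s_{E,l}\|^2 .$$
The last sum is a Hermitian form with kernel $B_{k,\lambda}\cap\mathcal J(\mathfrak a_p^{c/p})$, so it dominates a multiple of $|\ell(s)|^2$. Hence the slope at infinity is at most $(1+\epsilon)c$. Convexity proves the Claim.

(a) Apply the Claim to $B_{0,0}=\mathbb C$ with $c=b$. It gives $L_m'\le b$, and Lemma 2.3 concludes.

(b) Now $L_m'\to b$ uniformly on $[0,\infty)$. By Proposition 2.4(b), for each $t>0$ a subsequence of $\phi_t^m$ converges to $g_t^*\phi+bt$. Define an algebra automorphism $\Psi_t$ of $B$ by $\Psi_ts=e^{-kbt/2}(g_t^{-1})^*s$ on $B_k$. By dominated convergence,
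$$\|\Psi_ts\|_\phi^2=e^{bt}\lim\|s\|^2_{\phi_t^m}.$$

If $\ell$ vanishes on $\{\mathcal G>p\}$, the Claim with $c=p+b$ gives
$$|\ell(s)|^2\le C_\ell\, e^{pt}\|\Psi_ts\|^2\quad\text{for all }s\in B_{k,\lambda}.\tag{2.11}$$
If $\mathcal G(s)\ge p$ and $k\ge1$, then (2.5) gives
$$\|\Psi_ts\|^2\le C_s\,e^{-pt}.\tag{2.12}$$
The constants do not depend on $t$.

Estimate (2.12) also holds for $k=0$. To see this, fix a nonzero homogeneous $s'$ with positive $m$-degree. Since $B$ is a domain with finite-dimensional pieces, $\|\Psi_ts\|\,\|\Psi_ts'\|\le C\|\Psi_t(ss')\|$. Now apply (2.11) to $s'$ and (2.12) to $ss'$.

Choose adapted bases $s_j$ of all graded pieces. Define linear maps $\operatorname{gr}_{\mathcal G}B\to B$ by $\bar s_j\mapsto e^{p_jt/2}\Psi_ts_j$. In each degree they are bounded, by (2.12). Their inverses are bounded, by (2.11) for the dual basis. By (2.12), their failure to be multiplicative tends to zero as $t\to\infty$. A subsequential limit is the required isomorphism. ∎

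## 3. A germ degenerates to at most one shrinker

We say that graded algebras $A_i$ *converge* to $B$ if:

* they have the same Hilbert function as $B$;
* they are generated in a fixed finite set of degrees;
* under suitable graded linear isomorphisms $A_i\cong B$, their products converge degree by degree to that of $B$.

We say that $A$ *degenerates* to $B$ if the constant sequence converges to $B$. In that case the second condition follows from the others, because surjectivity of a linear map is an open condition. Also, $A$ is then a domain.

We use the restriction theorem for multiplier ideals in the following form.

**Lemma 3.1.** *Let $\mathcal C$ be a flat family, algebraic or analytic, over a smooth curve germ, with Gorenstein klt central fibre $\mathcal C_0$. Then $\mathcal C$ is normal and Gorenstein near $\mathcal C_0$. Let $\mathfrak A$ be an ideal not vanishing on $\mathcal C_0$, and fix a log resolution. Every local section of $\mathcal J(\mathcal C_0,\mathfrak A^c)$ extends to a function $h$ with*
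$$\operatorname{ord}_Eh+\operatorname{ld}_{(\mathcal C,\mathcal C_0)}(E)>c\operatorname{ord}_E\mathfrak A$$
*for all divisors $E\ne\mathcal C_0$ on the resolution. In particular, if $(\mathcal C_0,\mathfrak A^c)$ is klt, then so is $(\mathcal C,\mathfrak A^c)$ near $\mathcal C_0$.*

*Proof.* Normality and the Gorenstein property pass from a Cartier divisor to a neighbourhood of it. Let $\rho$ be the resolution, let $\tilde{\mathcal C}_0$ be the strict transform, and put
$$D=\sum_{E\ne\tilde{\mathcal C}_0}\big\lceil\operatorname{ld}_{(\mathcal C,\mathcal C_0)}(E)-1-c\operatorname{ord}_E\mathfrak A\big\rceil E .$$
Relative Kawamata–Viehweg vanishing gives $R^1\rho_*\mathcal O(D-\tilde{\mathcal C}_0)=0$. So $\rho_*\mathcal O(D)$ surjects onto $\rho_*\mathcal O_{\tilde{\mathcal C}_0}(D)=\mathcal J(\mathcal C_0,\mathfrak A^c)$. ∎

**Proposition 3.2.** *If $A_i$ converges both to $B=B(Z)$ and to $B'=B(Z')$, where $Z$ and $Z'$ are tame shrinkers, then $Z\cong Z'$ as shrinkers.*

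*Proof.* Present all the algebras as quotients of one graded polynomial ring, using bases of the generating degrees. In the multigraded Hilbert scheme [HS] we obtain points $h_i\to[B]$ and $g_ih_i\to[B']$, where the $g_i$ are changes of basis.

The set of pairs $(h,gh)$ is constructible, so curve selection applies. It gives flat graded algebras $\mathcal B,\mathcal B'$ over the local ring $\mathcal O$ of a smooth curve, with uniformizer $\epsilon$. Their central fibres are $B$ and $B'$, and $\mathcal B[\epsilon^{-1}]=\mathcal B'[\epsilon^{-1}]$.

Choose a homomorphism $\delta:\Gamma\to\mathbb Z$ that is positive on the nonzero degrees of $B$. Write $\epsilon^\delta\mathcal B'$ for the isomorphic algebra $\bigoplus_\gamma\epsilon^{\delta(\gamma)}\mathcal B'_\gamma$. By finite generation, after twisting $\mathcal B'$ we may assume that for some integer $k$,
$$\epsilon^{(k-1)\delta}\mathcal B'\subset\mathcal B\subset\epsilon^\delta\mathcal B'.$$

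The relative canonical modules are graded and invertible. So they are free, with generators $\Omega_{\mathcal B},\Omega_{\mathcal B'}$ of degree $(1,0)$. Up to a unit, $\Omega_{\mathcal B}=\epsilon^b\Omega_{\mathcal B'}$ for an integer $b$. Let $w$ be the order of vanishing along the central fibre of $\operatorname{Spec}\mathcal B'$. Its log discrepancy for the pair $(\operatorname{Spec}\mathcal B,\operatorname{Spec}B)$ is then $b$.

The images in $B$ of the ideals $\{w\ge p\}\subset\mathcal B$ form a filtration $\mathcal G$. By Lemma 3.1, applied with $E=w$, it satisfies the inclusion in Proposition 2.6(b) with constant $b$.

Choose homogeneous $\mathcal O$-bases $e_j'$ of $\mathcal B'$ and $e_j=\epsilon^{p_j}e'_j$ of $\mathcal B$. Then the $p_j$ are the jumping numbers of $\mathcal G$. Apply the same construction to $\epsilon^{k\delta}\mathcal B'\subset\epsilon^\delta\mathcal B$. It gives a filtration $\mathcal G'$ of $B'$ with
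$$p_j'=k\delta(\deg e_j)-p_j,\qquad b'=k\delta(1,0)-b .$$

Write $e_ie_j=\sum c_{ij}^le_l$. Both $\operatorname{gr}_{\mathcal G}B$ and $\operatorname{gr}_{\mathcal G'}B'$ have structure constants $c^l_{ij}(0)$ when $p_l=p_i+p_j$, and $0$ otherwise. So they are isomorphic.

By (2.6), $S_m(\mathcal G)+S_m(\mathcal G')\to b+b'$. By Proposition 2.6(a), this forces $S_m(\mathcal G)\to b$ and $S_m(\mathcal G')\to b'$. Part (b) then gives
$$B\cong\operatorname{gr}_{\mathcal G}B\cong\operatorname{gr}_{\mathcal G'}B'\cong B'.$$
So $(Z,\xi)\cong(Z',\xi')$, and Proposition 2.5 identifies the metrics. ∎

**Lemma 3.3.** *Suppose $A$ degenerates to $B=B(Z)$ with $Z$ tame. Then $\operatorname{Spec}A$ is Gorenstein and klt, with canonical generator of degree $(1,0)$, and Proposition 2.6(a) holds for $A$. Moreover, $A$ has an integer-valued filtration whose graded algebra is $B$.*

*Proof.* Curve selection gives $\mathcal B$ as above, now with $\mathcal B'=A\otimes\mathcal O$. Lemma 3.1 and the contracting torus action give the assertions about $\operatorname{Spec}A$.

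Given a filtration $\mathfrak a_p$ of $A$, reduce the ideals $\mathcal B\cap(\mathfrak a_p\otimes\mathcal O[\epsilon^{-1}])$ modulo $\epsilon$. This gives a filtration of $B$ with the same jumping numbers. By Lemma 3.1, its thresholds are at most those of the $\mathfrak a_p$. So Proposition 2.6(a) holds for $A$.

The proof of Proposition 3.2 now gives $\operatorname{gr}_{\mathcal G'}A\cong\operatorname{gr}_{\mathcal G}B\cong B$. This uses part (b) only for $B$. ∎

Fix $q$ and write $\mathcal R=\mathcal R_q$. A *soliton degeneration* is a pair $(\lambda,Z)$, where $\lambda$ is an order function, $Z$ is a tame shrinker, and $A=\operatorname{gr}_\lambda\mathcal R$ degenerates to $B(Z)$.

**Lemma 3.4.** *In a soliton degeneration, $\lambda$ is a normalized valuation. For every graded $\mathfrak n$-primary ideal $\mathfrak a$, the initial ideal in $A$ satisfies $\operatorname{lct}(\operatorname{in}\mathfrak a)\le\operatorname{lct}_o(\mathfrak a)$.*

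*Proof.* Since $A$ is a domain, $\lambda$ is multiplicative. The function $d=\lambda+am$ is nonnegative, and $\{d>0\}=\mathfrak n$. So $d\ge c\operatorname{ord}_{\mathfrak n}$, and $d$ extends to the completion $\hat{\mathcal R}$. By normality, $\hat{\mathcal R}$ is a domain of dimension $n+1$.

The colength of $\{d\ge p\}$ is $\dim B_{d<p}\ge cp^{n+1}$. So $\hat{\mathcal R}/\{d=\infty\}$ also has dimension $n+1$. Hence $d$ is finite on nonzero elements.

Choose homogeneous generators $y_1,\dots,y_N$ of $\mathfrak n$ whose initial forms generate $A$. Include among them elements of $\mathfrak a$ whose initial forms generate $\operatorname{in}\mathfrak a$. By successive approximation, each $h$ is a power series in monomials in the $y_k$ of $d$-weight at least $d(h)$. This has three consequences.

* We have $d\le C\operatorname{ord}_{\mathfrak n}$.
* The ideal $\mathfrak a_p=\{d\ge p\}$ is generated by the monomials of weight at least $p$.
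* Each of finitely many homogeneous generating relations of $A$ is the initial form of a formal relation among the $y_k$, hence also of a convergent one.

Choose $\delta:\Gamma\to\mathbb Z$ and an integer $\kappa$ with $\delta/\kappa$ so close to $d$ that these initial forms are unchanged. Embed $\mathsf C_q$ in $\mathbb C^N$ by $y$. Let $\mathcal C$ be the closure of $\{(y,t):t\ne0,\ t^\delta y\in\mathsf C_q\}$ near the origin.

This family is flat. Its central fibre is an $(n+1)$-dimensional subspace of the normal space $\operatorname{Spec}A$, so it equals $\operatorname{Spec}A$ near the vertex. Apply Lemma 3.1 to the ideal generated by those $y_k$ that were chosen in $\mathfrak a$. This gives the threshold inequality.

The canonical form $\Omega$ of $K_X$ generates the canonical sheaf of $\mathsf C_q$. Its pullback under $y\mapsto t^\delta y$ is therefore $t^e\tilde\Omega$, where $\tilde\Omega$ generates the relative canonical sheaf. Invariance under $(y,t)\mapsto(u^\delta y,t/u)$ shows that $\tilde\Omega|_{t=0}$ has $\delta$-weight $e$. So $e=\delta(1,0)$.

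Consider the part of the fibre over $t$ lying in a fixed small ball. Its image in $\mathsf C_q$ shrinks to $o$ as $t\to0$, and has $|\Omega|^2$-volume at least $c|t|^{2e}$. On this image, $|\mathfrak a_p|\le C|t|^{(1-\epsilon)\kappa p}$, where $\epsilon\to0$ as $\delta/\kappa\to d$. Therefore $\operatorname{lct}_o(\mathfrak a_p)\le e/((1-\epsilon)\kappa p)$. The right side tends to $a/p$. ∎

**Theorem 3.5.** *If $(\lambda,Z)$ is a soliton degeneration, then $\mathbb W(\lambda)=e^{\mathcal N+n}$, and $\mathbb W(\lambda')>\mathbb W(\lambda)$ for every other normalized valuation $\lambda'$. A germ has at most one soliton degeneration.*

*Proof.* The formula is Lemma 2.2, together with (2.3).

Let $\lambda'$ be normalized with constant $b$. The initial ideals of $\{\lambda'+bm\ge p\}$ form a filtration of $A$. By Lemmas 3.3 and 3.4, it satisfies $\limsup S_m\le b$.

Choose a basis of $\mathcal R_m$, modulo a high power of $\mathfrak n$, that is adapted to both valuations. Let $mx_j$ and $mx_j'$ be its values. The jumping numbers of the filtration are $m(x_j'+b)$. Summing over $x_j\le m$ and using (2.6), we get
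$$\limsup\sum c_jx_j'\le0=\lim\sum c_jx_j .$$
Put $\Phi(y)=e^y-1-y\ge0$. Then
$$\sum e^{-x_j'}=\sum e^{-x_j}(1+x_j-x_j')+\sum e^{-x_j}\Phi(x_j-x_j').$$
So for strict inequality it suffices to find $cm^n$ indices with $x_j\le C$ and $|x_j-x_j'|\ge c$.

Pick $\sigma\in\mathcal R_{m_0}$ with $\lambda(\sigma)\ne\lambda'(\sigma)$. By Lemma 2.2 and comparability, there are subspaces $E_k\subset\mathcal R_k$ of dimension at least $ck^n$ whose nonzero elements satisfy $|\lambda|,|\lambda'|\le Ck$. Fix a large $l$ and put $m=k(lm_0+1)$. On the nonzero elements of $\sigma^{lk}E_k$, the functions $\lambda/m$ and $\lambda'/m$ take values in disjoint compact intervals $I,I'$ that do not depend on $k$.

If $I<I'$, then $\sigma^{lk}E_k$ projects injectively to the span of the basis vectors with $x_j\le\max I$ and $x'_j\ge\min I'$. This gives the required indices. The case $I'<I$ is symmetric, because a bound on $x_j'$ gives a bound on $x_j$.

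Two soliton degenerations therefore have the same $\lambda$. By Proposition 3.2 they have the same $Z$. ∎

**Lemma 3.6.** *Only countably many real numbers occur as weights of tame shrinkers.*

*Proof.* Consider the abstract lattice $\Gamma$, its element $(1,0)$, the homomorphism $m$, and the Hilbert function of $B$ on $\Gamma$. There are countably many such data, since each Hilbert function is that of a monomial ideal.

These data determine the homomorphism $\lambda:\Gamma\to\mathbb R$. Indeed, let $\lambda'\ne\lambda$ come from another tame shrinker with the same data. By (2.6), $\sum c_jx_j'\to0$. The preceding computation, carried out in $B$, gives $\mathbb W(\lambda')>\mathbb W(\lambda)$. By symmetry, the reverse inequality also holds, which is impossible. ∎

**Remark 3.7 (comparison with [SZ]).** Suppose $\pi$ is a morphism of projective varieties. In Lemma 3.4, $\delta$ defines a divisorial valuation with log discrepancy $\delta(1,0)$, and $\delta/\kappa\to d$. By lower semicontinuity, $\operatorname{ld}(d)\le a$. Thus $\lambda=v-cm$ for a valuation $v$ on $X$ with $\operatorname{ld}(v)\le c$. Minimality forces $c=\operatorname{ld}(v)$, so $v$ is the Sun–Zhang minimizer.

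An equivariant special test configuration is given by a valuation $w$ on the cone. It satisfies the inclusion in Proposition 2.6(b) with $b=\operatorname{ld}(w)$, and its Futaki invariant is a positive multiple of $b-\lim S_m$. So $\operatorname{Proj}A$ is K-semistable and $Z$ is K-polystable.

## 4. Lifting sections from a blow-up limit

### 4.1 Quoted results

Put $\tau=T-t$, and let $\nu_{y,t;s}$ denote the conjugate heat kernel measures.

**(F1)** [JS3, Theorem 1.1, Proposition 2.1; JS4, §2]. We have $|R|\le C/\tau$ and $\pi^*\omega_Y\le C\omega(t)$. The metrics $\omega(t)/\tau$ satisfy a uniform Sobolev inequality, and two-sided volume bounds on balls of radius at most one.

**(F2)** [JS4, Theorem 1.1, Lemma 4.1]. Every fibre of $\pi$ has diameter at most $C\sqrt\tau$. Also $\int\operatorname{dist}_s(y,\cdot)^2\,d\nu_{y,t;s}\le C(t-s)$.

Combining (F2) with monotonicity of the Wasserstein distance [Ba] gives
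$$\operatorname{dist}_s\le\operatorname{dist}_t+C\sqrt{t-s}\qquad(s<t).\tag{4.1}$$
It also shows that $\nu_{y,t;s}$ converges, as $(\pi(y),t)\to(q,T)$, to a conjugate heat flow $\nu^q_s$ that is continuous in $q$. Its Nash entropy $\mathcal N_q(\tau)$ is continuous in $q$, and increases to a limit $\mathcal N(q)$ as $\tau\downarrow0$. The Gaussian density is $e^{\mathcal N(q)}$.

Let $\Sigma\subset Y$ be a compact set on which $\mathcal N(q)$ is constant. For Theorem A it is a single point. Choose base points $x_q\in\pi^{-1}(q)$.

**(F3)** Let $q_i\in\Sigma$ and $\tau_i\to0$. A subsequence of the flows $\omega_i(t)=\tau_i^{-1}\omega(T+\tau_it)$, based at $x_{q_i}$, converges to the flow $|t|\gamma^*_{-\log|t|}\omega$ of a shrinker $Z$ with entropy $\mathcal N(q_i)$. The convergence is pointed Gromov–Hausdorff at each time. The metrics, complex structures and densities of $\nu^{q_i}$ converge smoothly on $Z_{\rm reg}\times(-\infty,0)$. The singular set has Minkowski codimension at least four.

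For a fixed point this is [JS4, Theorem 1.3]. For moving points, Dini's theorem shows that $\mathcal N_q(\tau)$ converges uniformly on $\Sigma$. The $\mathbb F$-limit is then again a soliton ([Ba]; see [JS3, Theorem 3.1]). As for a fixed point, the heat kernel bounds under bounded scalar curvature [BZ] upgrade this to Gromov–Hausdorff convergence.

**(F4)** [HZ, Theorems A–C]. Such a limit $Z$ is a simply connected polarized Fano fibration, with $\xi=\nabla^{1,0}f$. Its metric and analytic topologies and regular sets agree, and $\omega$ has locally bounded potentials.

We record some direct consequences.

* Volumes converge, and there are cutoffs $\chi\in C_c^\infty(Z_{\rm reg})$ tending to $1$ with $\int|\nabla\chi|^2|s|^2e^{-(m+1)\phi}\to0$ for any given $s\in B_m$. Both follow from the codimension bound.
* Uniformly over all limits, $\sqrt r$ is Lipschitz, $r(x_\infty)\le C$, and $r\ge c\operatorname{dist}(x_\infty,\cdot)^2-C$. The last two follow from (F2) and Bamler's Gaussian upper bound.
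* Conditions (T1) and (T2) hold. For (T1), note that $\phi$ differs from a bounded local potential by a function pluriharmonic on $Z_{\rm reg}$, which extends by normality.
* $H^1(Z_{\rm reg},\mathbb R)=H^1(Z,\mathbb R)=0$, because the regional fundamental groups of klt singularities are finite [Br].

### 4.2 Normalizing the Ricci potential

Fix a convergent sequence as in (F3), with $q_i\to q$. Let $V$ be a Stein neighbourhood of $q$ on which $\omega_Y$ has a potential, and put $M=\pi^{-1}(V)$. By (F1), rescaled balls of fixed radius about $x_{q_i}$ project into arbitrarily small neighbourhoods of $q$.

Ricci potentials on $M$ are defined only up to pluriharmonic functions, which can be very large after rescaling. The next lemma removes this ambiguity.

**Lemma 4.1.** *There are holomorphic functions $F_i$ on $M$, and smooth functions $w_i$ on $\{F_i\ne0\}$, such that $\operatorname{Ric}+i\partial\bar\partial w_i=\omega_i$ at time $-1$. On each ball of fixed radius about $x_{q_i}$, the function $F_i$ has no zeros for large $i$, and $w_i\to f$ uniformly.*

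*Proof.* Add a potential of $\pi^*\omega_Y$ to the function $U$ of [JS3, Lemma 4.1], and rescale. This gives functions $u_i$ on $M\times[-2,-1]$ with
$$i\partial\bar\partial u_i=\tfrac12(\omega_i-|t|\operatorname{Ric}),\qquad\partial_tu_i=\Delta u_i=\tfrac12(n-|t|R).$$
On the limit, $u_\infty=\frac{|t|}2\gamma^*_{-\log|t|}\theta$ satisfies the same equations.

*Step 1: convergence on the regular part.* Work at $t=-2$. On the convergence charts put $b_i=u_i-u_\infty$, so that $dd^cb_i\to0$ smoothly. By Hodge theory, on any compact smooth domain $d^cb_i$ is a closed form plus a form tending to zero. Since $H^1(Z_{\rm reg},\mathbb R)=0$, closed forms on a sufficiently large domain are exact on a given one. So there are real functions $b_i'$ with $\bar\partial(b_i+ib_i')\to0$ locally smoothly.

Put $E_i=e^{(b_i+ib_i')/2}$, so that $|E_i|^2e^{-u_i}=e^{-u_\infty}$. The metric $e^{-u_i}dV$ has curvature $\omega_i/2$. Apply (H) on $M$ with $m=0$ to $\chi E_i$, and let $\chi\to1$ diagonally. We obtain holomorphic functions $F_i$ with $F_i/E_i\to1$ on $Z_{\rm reg}$. Thus $\rho=|F_i|^2e^{-u_i}$ satisfies
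$$\int_M\rho\,dV\le C,\qquad\rho\to e^{-u_\infty}\ \text{ locally smoothly on }Z_{\rm reg}.$$

Since $\partial_t\rho=-\frac12(n-|t|R)\rho$, both statements persist for $t\in[-2,-1]$. Also $\Delta\rho\ge-C\rho$. So Moser iteration gives $\rho\le C$ over a fixed neighbourhood $V'\Subset V$ of $q$.

*Step 2: a gradient bound.* Where $F_i\ne0$, the function $w=-\log\rho$ solves the heat equation. The function $Q=\rho|\partial w|^2=|\partial F_i-F_i\partial u_i|^2e^{-u_i}$ is smooth on $M$. Direct computation gives $\Box\rho=-Q$ and
$$\Box Q=\rho\big(-|w_{kl}-w_kw_l|^2-|w_{k\bar l}|^2+2w_{k\bar l}w_{\bar k}w_l\big),$$
$$Q_k=\rho\big((w_{kl}-w_kw_l)w_{\bar l}+w_{k\bar l}w_l\big).$$
Hence, where $Q>0$,
$$\Box Q\le-\frac{|\partial Q|^2}{2Q}+C(1+|\operatorname{Ric}|)Q .$$

We absorb the Ricci term using $\Box R=|\operatorname{Ric}|^2$. Choose $C_0$ with $1\le R+C_0\le C$, and put $h=(R+C_0)^{-1/2}$. Then
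$$\Box h\le-ch|\operatorname{Ric}|^2-3|\partial h|^2/h .$$
Let $H=hQ$, $y_1=|\partial Q|/Q$ and $y_2=|\partial h|/h$. We get
$$\frac{\Box H}H\le-\tfrac12y_1^2+2y_1y_2-3y_2^2+C\le-c\frac{|\partial H|^2}{H^2}+C.$$

Let $\zeta$ be the pullback of a cutoff supported in $V'$ and equal to $1$ near $q$. By (F1), its gradient and Laplacian are bounded. So $\Box(\zeta^2H)\le CH$. For large $C_1$, the function $(t+2)\zeta^2H+C_1\rho$ is therefore a strict subsolution where $H>0$. It is bounded where $H=0$ and on the parabolic boundary. The maximum principle gives $\zeta^2Q\le C$ at $t=-1$.

So $\sqrt\rho$ is uniformly Lipschitz at time $-1$ on balls of fixed radius. It converges on the dense regular set, hence uniformly, to $e^{-\theta/4}>0$. Take $w_i=-2\log\rho+\mathcal N+n$. ∎

A *lift* of $s\in B_m$ is a sequence of holomorphic sections $\sigma_i$ of $-mK_X$ with the following properties at time $-1$. They are defined on balls about $x_{q_i}$ with radii tending to infinity. They are uniformly bounded on each ball of fixed radius, and they converge smoothly to $s$ on $Z_{\rm reg}$. Sums and products of lifts are lifts.

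**Proposition 4.2.** *Every $s\in B_m$, $m\ge0$, has a lift, and $Z$ is tame.*

*Proof.* The manifold $M\cap\{F_i\ne0\}$ is weakly pseudoconvex, and the metric $e^{-\phi_i}=e^{-w_i}dV$ on it has curvature $\omega_i$. Transplant $\chi s$ to $X$, apply (H), and let $\chi\to1$ diagonally. This gives holomorphic sections $\sigma_i\to s$ with $\|\sigma_i\|_{\phi_i}\to\|s\|_\phi$.

The function $|\sigma_i|^2e^{-m\phi_i}$ is a subsolution of $\Delta+mn$. By Moser iteration, its value at $y$ is at most $C(m+1)^n$ times its integral over the unit ball about $y$. Since $w_i\to f$ uniformly on bounded sets, $\sigma_i$ is a lift. On that unit ball, $f\le2f(y)+C$. So the same inequality gives (T3) in the limit. ∎

## 5. The valuation defined by the flow

### 5.1 Nested domains

Let $\omega_j=e^j\omega(T-e^{-j})$. By self-similarity, every limit in (F3) arises from scales $\tau_i=e^{-j_i}$ with $j_i\in\mathbb N$. We first construct functions $r_j=r_{q,j}$ that converge uniformly to $r$ along every convergent sequence.

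Fix a large $L$. Choose $D$ so that $r>2L$ beyond distance $D-1$ from $x_\infty$ in every limit. Choose $\Lambda$ larger than the supremum and the Lipschitz constant of $r$ on the ball of radius $D+1$, again in every limit.

Write $\nu^q=e^{-f_j}dV_{\omega_j}$ at time $T-e^{-j}$. On the closed $\omega_j$-ball of radius $D$ about $x_q$, let $r_j$ minimize
$$\int\min\big(1,\ |r_j-(f_j-\mathcal N(q)+1)|\big)\,dV_{\omega_j}$$
among $\Lambda$-Lipschitz functions bounded by $\Lambda$. Along a convergent sequence, $r$ is a uniform limit of competitors, so the minimum tends to zero. By Arzelà–Ascoli, $r_j\to r$ uniformly.

Put $U_j=\{r_j<L\}$. If $L$ is large, then for all large $j$, uniformly in $q\in\Sigma$,
$$\pi^{-1}(q)\subset U_{j+1}\subset\{r_j<3L/4\}.\tag{5.1}$$
It suffices to check this along convergent sequences. The first inclusion follows from (F2).

For the second, a point of $U_{j+1}$ lies within $\omega_{j+1}$-distance $1$ of a point in a fixed compact regular chart with $r<L$. By (2.1), that second point has $r_j\le L/e+C$. By (4.1), the two points are at bounded $\omega_j$-distance. Since $\sqrt r$ is uniformly Lipschitz, the inclusion follows.

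By (F1), the $U_j$ form a neighbourhood basis of the fibre. Fix $m$. Let $\mathcal H_j$ be the space of holomorphic sections of $-mK_X$ on $U_j$ with
$$\|\sigma\|_j^2=\int_{U_j}|\sigma|^2_{\omega_j}\,dV_{\omega_j}<\infty.$$
Then $\mathcal R_m=\varinjlim\mathcal H_j$.

On a limit $Z$, define $\mathcal H$ in the same way on $\{r<L\}$. Weight vectors on this set extend to $Z$ by the flow $\gamma_t$. So $\mathcal H$ is the orthogonal sum of the $B_{m,\lambda}$, and $P=\gamma_{-1}^*$ acts on $B_{m,\lambda}$ by $e^{-\lambda/2}$.

Along a convergent sequence $(q_i,j_i)$ we have two facts. They follow from (5.1), Moser iteration and volume convergence.

* **Compactness.** A bounded sequence $\sigma_i\in\mathcal H_{j_i}$ subconverges on the regular part to some $s\in\mathcal H$. We have $\|s\|\le\liminf\|\sigma_i\|_{j_i}$, and $\|\sigma_i\|_{j_i+l}\to\|P^ls\|$ for every $l\ge1$.
* **Lifting.** If $\sigma_i$ is a lift of $s\in B_m$, the norms also converge for $l=0$.

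### 5.2 The spectrum does not depend on the limit

Let $e_k(q,j)$ be the $k$-th singular value of the restriction map $\mathcal H_j\to\mathcal H_{j+1}$, taken to be zero if $\dim\mathcal H_j<k$. By the two facts and the max–min principle, $e_k(q_i,j_i)$ converges to the $k$-th eigenvalue of $P$.

The sequence $(q_i,j_i+1)$ has the same limit $Z$. So $e_k(q,j+1)-e_k(q,j)\to0$ uniformly on $\Sigma$. For fixed $q$, the limit values of $e_k(q,j)$ therefore form an interval. By Lemma 3.6 this interval is a point. Hence all tangent flows at $q$ have the same Hilbert function $\dim B_{m,\lambda}$.

Assume from now on that this function is the same for all $q\in\Sigma$. Then every limit along $(q_i,j_i)$ also has this Hilbert function. Otherwise, letting $j$ run from $j_i$ to $\infty$ at the point $q_i$ would produce a whole interval of limit values.

### 5.3 Three circles

For $0\ne\sigma\in\mathcal H_j$, put $N_j(\sigma)=\log(\|\sigma\|^2_j/\|\sigma\|^2_{j+1})\in[-C,\infty]$.

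**Lemma 5.1.** *Suppose $c$ is not a weight of $B_m$. Then for $j\ge j_0(c)$ and all $q\in\Sigma$, the inequality $N_j(\sigma)\le c$ implies $N_{j+1}(\sigma)<c$.*

*Proof.* Otherwise, normalize counterexamples by $\|\sigma\|_{j+1}=1$. A limit $s$ satisfies $\|s\|^2\le e^c$, $\|Ps\|=1$ and $\|P^2s\|^2\le e^{-c}$. Hence
$$0\ge e^{-c}\|s\|^2+e^c\|P^2s\|^2-2\|Ps\|^2=\sum_\lambda e^{-\lambda}\big(e^{\lambda-c}+e^{c-\lambda}-2\big)\|s_\lambda\|^2>0,$$
a contradiction. ∎

So for each nonzero germ $\sigma\in\mathcal R_m$, the limit
$$\lambda_q(\sigma)=\lim_j N_j(\sigma)=-\lim_j\tfrac1j\log\|\sigma\|_j^2$$
exists in $\mathbb R\cup\{\infty\}$. A finite value is a weight, because a normalized limit $s$ satisfies $\|P^ls\|^2=e^{-l\lambda_q(\sigma)}$ for all $l\ge1$. The triangle inequality and the bound $\sup_{U_{j+1}}|\sigma|_{\omega_{j+1}}\le C\|\sigma\|_j$ show that $\lambda_q$ is an order function.

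**Proposition 5.2.** *Let $(q_i,j_i)$ converge to $Z$. Then $A_i=\operatorname{gr}_{\lambda_{q_i}}\mathcal R_{q_i}$ has the Hilbert function of $B=B(Z)$. Under suitable graded linear isomorphisms, its product converges to that of $B$.*

*Proof.* Choose lifts $\ell_i(s)$ depending linearly on $s$. Let $c$ not be a weight of $B_m$.

*Dimensions.* For large $i$, every nonzero element of $\ell_i(B_{m,<c})$ has $N_{j_i}<c$. By Lemma 5.1, the map
$$\ell_i:B_{m,<c}\to\mathcal R_m/\{\lambda_{q_i}>c\}\tag{5.2}$$
is injective.

For surjectivity, fix $q$ and a finite-dimensional subspace $E\subset\mathcal R_m$ that meets $\{\lambda_q>c\}$ only in $0$. The open sets $\{N_j<c\}$ increase for large $j$ and cover the unit sphere of $E$. So $N_j<c$ on all of $E\setminus0$ for large $j$. Convergence of the singular values gives $\dim E\le\dim B_{m,<c}$. Thus (5.2) is an isomorphism. Applying this to the constant sequence at each $q$ gives the Hilbert function of $\operatorname{gr}_{\lambda_q}\mathcal R_q$.

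*Products.* Let $\sigma_i$ be any lift of $s\in B_m$. Define $b_i\in B_{m,<c}$ by the condition $\lambda_{q_i}(\sigma_i-\ell_ib_i)>c$. We claim that
$$b_i\to s_{<c},\tag{5.3}$$
where $s_{<c}$ is the part of $s$ of weight less than $c$.

By Lemma 5.1, an element $\sigma\in\mathcal H_{j_i}$ with $\lambda_{q_i}(\sigma)>c$ satisfies $\|\sigma\|^2_{j_i+l}\le e^{-lc}\|\sigma\|^2_{j_i}$ for all $l$. So a bounded limit of such elements has no component of weight less than $c$. If $b_i$ were unbounded, dividing by $|b_i|$ would contradict this. Any limit $b$ of the $b_i$ then satisfies $(s-b)_{<c}=0$. This proves (5.3).

Apply (5.3) with $c$ just below a weight $\lambda$. It lets us modify the lifts by $o(1)$ so that $\lambda_{q_i}\ge\lambda$ on $\ell_i(B_{m,\lambda})$. By (5.2), the modified lifts induce isomorphisms $B_{m,\lambda}\to(A_i)_{m,\lambda}$ for large $i$.

Finally, let $s,s'$ have weights $\lambda,\lambda'$. Apply (5.3) to the lift $\ell_i(s)\ell_i(s')$ of $ss'$, with $c$ just above $\lambda+\lambda'$. This shows that the products converge. ∎

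## 6. Proofs of the main results

**Proof of Theorem A.** Take $\Sigma=\{q\}$. By Propositions 4.2 and 5.2, every tangent flow $Z$ at $q$ gives a soliton degeneration $(\lambda_q,Z)$. By Theorem 3.5, there is only one soliton degeneration. Its definition involves only the ring $\mathcal R_q$, which depends only on the germ. Parts 1 and 3 are Lemma 3.4 and Theorem 3.5. Part 2 is Lemma 3.3. ∎

The Type I bounds need moving base points. Write $A_q=\operatorname{gr}_{\lambda_q}\mathcal R_q$.

**Proposition 6.1.** *Let $\Sigma\subset Y$ be compact. Suppose the $A_q$, for $q\in\Sigma$, have the same Hilbert function, and $A_{q_i}$ converges to $B(Z_q)$ whenever $q_i\to q$ in $\Sigma$. Then for such $q_i$ and any $\tau_i\to0$, every blow-up limit based at points of $\pi^{-1}(q_i)$ is $Z_q$.*

*Proof.* The density is constant on $\Sigma$ by Theorem A, so §§4–5 apply. If $Z$ is a limit, then $A_{q_i}$ converges to $B(Z)$ by Proposition 5.2. Proposition 3.2 gives $Z\cong Z_q$. ∎

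**Proof of Corollaries B and D.** Suppose $Y$ is smooth of dimension $k$ at $q$, the map $\pi$ is flat, and the fibre $F$ is a Kähler–Einstein Fano manifold or orbifold. By Kawamata–Viehweg vanishing, $\pi_*\mathcal O(-mK_X)$ is free near $q$ and commutes with base change. So for $\lambda=\operatorname{ord}_{\mathfrak m_q}-km$,
$$\operatorname{gr}_\lambda\mathcal R_q=\mathbb C[z_1,\dots,z_k]\otimes\bigoplus_mH^0(F,-mK_F)=B(\mathbb C^k\times F).$$
Theorem A(3) gives $Z_q=\mathbb C^k\times F$.

In Corollary D, the singular fibres are cubic surfaces with one node. These are Kähler–Einstein orbifolds [OSS]. So $Z_q$ is singular, which is impossible for a Type I flow.

In Corollary B, the algebra $\bigoplus\pi_*\mathcal O(-mK_X)$ is locally finitely generated, and its graded pieces are locally free. Local frames show that Proposition 6.1 applies with $\Sigma=Y$.

Suppose $(T-t_i)|\mathrm{Rm}|(y_i,t_i)\to\infty$. Pass to a subsequence with $\pi(y_i)\to q$. The blow-ups at $y_i$ at scale $T-t_i$ then subconverge to the smooth space $\mathbb C^k\times F_q$, so they converge smoothly. This is a contradiction. ∎

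**Proof of Corollary C.** For $q\in\Sigma$, the lowest weight in the Taylor expansion on $\mathbb C^k\times N$ is a valuation. Its graded algebra is $B(\mathbb C^k\times N)$. So $Z_q=\mathbb C^k\times N$, and Proposition 6.1 applies to $\Sigma$. Put $E=\pi^{-1}(\Sigma)$. Then for every $D$,
$$\tau|\mathrm{Rm}|\le C_D\quad\text{wherever }\operatorname{dist}_t(\cdot,E)\le D\sqrt\tau.\tag{6.1}$$

We claim that there is a compact set $K\subset N$ with the following property. In every blow-up based on $E$, the limit of $E$ lies in $\mathbb C^k\times K$ and meets every slice $\{z\}\times K$.

By Proposition 6.1, each point of $E$ is within bounded rescaled distance of a point where $\tau|\mathrm{Rm}|\ge c$. The curvature of $N$ decays at infinity, so this gives the containment.

For the second assertion, lift the coordinates of $\mathbb C^k$ to holomorphic maps $z_i$, using Proposition 4.2. Let $K'$ be a relatively compact neighbourhood of $K$. For a large $\rho$, consider the part of $E$ in the chart $\{|z|<\rho+1\}\times K'$ where $|z_i|<\rho$. It is nonempty, and by the containment $z_i$ maps it properly to the ball of radius $\rho$.

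The fibres of this map are compact analytic subsets lying over a Stein set. So their components lie in fibres of $\pi$, and have dimension at most $\dim E-k$. By Remmert's theorem the image is a closed analytic set of dimension $k$, hence the whole ball. This proves the claim.

Since $N$ is asymptotically conical, the claim has the following consequence. If $D$ is large and $t\ge t_0(D)$, then a point $y$ with $\operatorname{dist}_t(y,E)=D\sqrt\tau$ is the centre of an almost Euclidean ball whose radius is a large multiple of $\sqrt\tau$. Pseudolocality [Pe, Theorem 10.3] gives
$$|\mathrm{Rm}|(y,t')\le \frac{C}{T-t}\le\frac C{T-t'}\qquad(t\le t'<T).\tag{6.2}$$

Now take any $(y,t')$ with $t'\geq t_0$ that is not covered by (6.1). Either $\operatorname{dist}_t(y,E)=D\sqrt{T-t}$ for some $t\in[t_0,t']$, and (6.2) applies. Or $y$ lies in the fixed compact set $\{\operatorname{dist}_{t_0}(\cdot,E)\ge D\sqrt{T-t_0}\}$. This set is disjoint from $E$, so the curvature stays bounded on it [CT]. Hence the flow is Type I. ∎

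## References

* [Ba] R. Bamler, *Entropy and heat kernel bounds on a Ricci flow background*, arXiv:2008.07093; *Compactness theory of the space of super Ricci flows*, Invent. Math. 233 (2023); *Structure theory of non-collapsed limits of Ricci flows*, arXiv:2009.03243.
* [BZ] R. Bamler, Q. S. Zhang, *Heat kernel and curvature bounds in Ricci flows with bounded scalar curvature*, Adv. Math. 319 (2017).
* [Be] B. Berndtsson, *Curvature of vector bundles associated to holomorphic fibrations*, Ann. of Math. 169 (2009); *A Brunn–Minkowski type inequality for Fano manifolds and some uniqueness theorems in Kähler geometry*, Invent. Math. 200 (2015).
* [BX] H. Blum, C. Xu, *Uniqueness of K-polystable degenerations of Fano varieties*, Ann. of Math. 190 (2019).
* [Br] L. Braun, *The local fundamental group of a Kawamata log terminal singularity is finite*, Invent. Math. 226 (2021).
* [CCHZ] C. Cifarelli, R. Conlon, M. Hallgren, J. Zhang, *Finite time singularities of the Ricci flow on compact Kähler surfaces are of Type I*, arXiv:2609.16733.
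* [CHM] R. Conlon, M. Hallgren, Z. Ma, *Non-collapsed finite time singularities of the Ricci flow on compact Kähler surfaces are of Type I*, preprint (2025).
* [CSW] X. Chen, S. Sun, B. Wang, *Kähler–Ricci flow, Kähler–Einstein metric, and K-stability*, Geom. Topol. 22 (2018).
* [CT] T. Collins, V. Tosatti, *Kähler currents and null loci*, Invent. Math. 202 (2015).
* [De] J.-P. Demailly, *Estimations L² pour l'opérateur ∂̄ d'un fibré vectoriel holomorphe semi-positif au-dessus d'une variété kählérienne complète*, Ann. Sci. ENS 15 (1982).
* [DS] S. Donaldson, S. Sun, *Gromov–Hausdorff limits of Kähler manifolds and algebraic geometry, II*, J. Differential Geom. 107 (2017).
* [DSz] R. Dervan, G. Székelyhidi, *The Kähler–Ricci flow and optimal degenerations*, J. Differential Geom. 116 (2020).
* [EZ] C. Esparza, J. Zhang, *A Matsushima theorem, uniqueness and K-polystability for Kähler–Ricci shrinkers*, arXiv:2610.03592.
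* [FIK] M. Feldman, T. Ilmanen, D. Knopf, *Rotationally symmetric shrinking and expanding gradient Kähler–Ricci solitons*, J. Differential Geom. 65 (2003).
* [HL] J. Han, C. Li, *Algebraic uniqueness of Kähler–Ricci flow limits and optimal degenerations of Fano varieties*, Geom. Topol. 28 (2024).
* [HMQWZ] J. Han, M. Miao, L. Qi, L. Wang, T. Zhang, *Stable degenerations of log Fano fibration germs*, arXiv:2603.09269.
* [HS] M. Haiman, B. Sturmfels, *Multigraded Hilbert schemes*, J. Algebraic Geom. 13 (2004).
* [HZ] M. Hallgren, J. Zhang, *Singular Kähler–Ricci shrinkers and polarized Fano fibrations*, arXiv:2605.25213.
* [JS1], [JS2] W. Jian, J. Song, *Finite-time singularities of the Kähler–Ricci flow on Fano bundles*, I and II, arXiv:2609.02878 and 2609.20513.
* [JS3], [JS4] W. Jian, J. Song, *Type I estimates for the Kähler–Ricci flow*, I and II, arXiv:2609.39620 and 2610.22941.
* [Li] C. Li, *On rotationally symmetric Kähler–Ricci solitons*, arXiv:1004.4049.
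* [OSS] Y. Odaka, C. Spotti, S. Sun, *Compact moduli spaces of del Pezzo surfaces and Kähler–Einstein metrics*, J. Differential Geom. 102 (2016).
* [Pe] G. Perelman, *The entropy formula for the Ricci flow and its geometric applications*, arXiv:math/0211159.
* [SZ] S. Sun, J. Zhang, *Kähler–Ricci shrinkers and Fano fibrations*, arXiv:2410.09661.
* [XZ1] T. Xu, Z. Zhang, *Finite time Type I singularities of the Kähler Ricci flow*, arXiv:2608.17458.
* [XZ2] T. Xu, Z. Zhang, *Collapsed finite time singularities of the Kähler–Ricci flow on complex surfaces are of Type I*, arXiv:2609.18834.
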